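\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Exotic cosmetic surgeries on hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to finitely many exceptions, the pairs of slopes along which a hyperbolic knot in the $3$-sphere can admit exotic cosmetic surgeries.
They are the pairs $\{n,-n\}$ and $\{1/n,-1/n\}$, and each of them is realized by infinitely many chiral knots, with hyperbolic surgered manifolds.
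The restriction follows from a theorem valid in all $3$-manifolds: if one of two cosmetic slopes on a hyperbolic knot is longer than a universal constant, then the pair comes from an orientation-reversing cyclic symmetry of a link exterior.
In particular, the distance between purely cosmetic slopes on a hyperbolic knot is universally bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper, we study when two Dehn surgeries on a hyperbolic knot give the same manifold.
Let $X$ be the exterior of a knot in a closed oriented $3$-manifold, and let $X(s)$ be its Dehn filling along a slope $s$.
A pair of distinct slopes $s,t$ is \emph{purely} (resp.\ \emph{chirally}) \emph{cosmetic} if there is an orientation-preserving (resp.\ orientation-reversing) homeomorphism $X(s)\to X(t)$.
A cosmetic pair is \emph{exotic} if no self-homeomorphism of $X$ takes $s$ to $t$.

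The Cosmetic Surgery Conjecture \cite{Gordon} predicts that a hyperbolic knot has no purely cosmetic pair.
A proof for knots in $S^3$ was recently announced in \cite{OpenAI}; see also \cite{Lee} for elliptic manifolds.
We will not use these results.
For a general hyperbolic $X$, Bleiler, Hodgson and Weeks \cite{BHW} showed that sufficiently long slopes never form an exotic pair.
Futer, Purcell and Schleimer \cite{FPS} gave an explicit bound, which tends to infinity as the systole of $X$ tends to zero.

On the other hand, exotic chirally cosmetic pairs exist.
The first hyperbolic knot having such a pair with hyperbolic fillings was found by Ichihara and Jong, with a computer verification by Masai \cite{IJ}.
Their example comes from a rotatory reflection.
Ren \cite{Ren} formulated a general construction from cyclic symmetries of link exteriors.
Applying it to a Brunnian link verified by computer, he obtained an asymmetric hyperbolic knot in $S^3$ with the cosmetic pair $\{1/n,-1/n\}$ for each sufficiently large $n$.
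He also speculated that most cosmetic surgeries arise from his construction.

This leaves two questions: which pairs of slopes occur, and is there any other mechanism?
We answer both outside a universally bounded range.
The paper is organized as follows.

In Section~\ref{sec:prelim}, we recall Ren's construction and the facts on cone deformations that we need.

In Section~\ref{sec:short}, we prove our main estimate (Theorem~\ref{thm:sum}).
It bounds the \emph{sum} of the relative changes in length of all short geodesics during a long Dehn filling, independently of their number.

In Section~\ref{sec:long}, we show that there is a universal constant $L_0$ with the following property (Theorem~\ref{thm:structure}).
On any hyperbolic knot in any $3$-manifold, a cosmetic pair containing a slope of normalized length at least $L_0$ arises from Ren's construction, and is not purely cosmetic.
Thus the Cosmetic Surgery Conjecture holds for hyperbolic knots whenever the distance between the slopes is at least $L_0^2$.

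In Section~\ref{sec:sphere}, we deduce that, apart from $\{n,-n\}$ and $\{1/n,-1/n\}$, only finitely many pairs of rational numbers occur as exotic cosmetic pairs on hyperbolic knots in $S^3$ (Theorem~\ref{thm:restriction}).

In Section~\ref{sec:examples}, we realize both $\{n,-n\}$ and $\{1/n,-1/n\}$, for every $n\ge1$, by infinitely many chiral hyperbolic knots in $S^3$ whose surgered manifolds are hyperbolic (Theorem~\ref{thm:main}).
No computer calculation is used.

\begin{remark}
We have not computed $L_0$, since one step of the proof is a compactness argument.
We do not know whether the finitely many exceptional pairs actually occur, and we do not settle the Cosmetic Surgery Conjecture when both slopes are shorter than $L_0$.
\end{remark}

\section{Dehn filling and cone deformation}\label{sec:prelim}

Throughout, $X$ is a compact oriented $3$-manifold with a single torus boundary, whose interior is complete hyperbolic of finite volume.
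A constant is \emph{universal} if it depends on neither the manifold nor the slopes.
The letters $C$ and $c$ in inequalities denote positive universal constants, which may change from line to line.

\subsection{Slopes}

The \emph{normalized length} $L(s)$ of a class $s\in H_1(\partial X)$ is its length on a cusp torus rescaled to have area one.
The distance between two slopes satisfies
\begin{equation}\label{eq:distance}
\Delta(s,t)\le L(s)L(t).
\end{equation}
For a slope $t$ and an integer $j\ge1$, let $X(jt)$ be the orbifold with underlying space $X(t)$ and cone angle $2\pi/j$ along the core.
By \cite[Theorems~1.2 and~5.12]{HK08}, there are positive continuous functions $v_\pm$ on $[8,\infty)$, independent of $X$ and tending to zero at infinity, with the following property.
If $L(jt)\ge 8$, then $X(jt)$ is hyperbolic and
\[
v_-(L(jt))\le \vol X-\vol X(jt)\le v_+(L(jt)).
\]

\begin{lemma}\label{lem:partner}
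For every $a\ge8$ there is $b\ge a$, independent of $X$, such that if $\{s,t\}$ is a cosmetic pair and $L(s)\ge b$, then $L(t)\ge a$.
\end{lemma}

\begin{proof}
Suppose that $L(s)\ge a>L(t)$, and choose $j$ with $a\le L(jt)\le 2a$.
A manifold covering $X(jt)$ with finite degree $d$ maps to $X(t)$ with degree $d$.
Comparing simplicial volumes, we have $\vol X(jt)\ge\vol X(t)=\vol X(s)$.
Hence $v_+(L(s))\ge\min_{[a,2a]}v_->0$, and this bounds $L(s)$.
\end{proof}

\subsection{Cyclic pairs}\label{subsec:cyclic}

The following is \cite[Construction~2.1]{Ren}, except that we allow $k=1$.
Let $N$ be an oriented hyperbolic manifold with boundary tori $T_0,\dots,T_{k-1}$.
Let $\varphi$ be a self-homeomorphism of finite order with $\varphi(T_i)=T_{i+1}$, the indices being taken modulo $k$.
Given a slope $s$ on $T_0$, put
\[
s_i=\varphi^i(s),\qquad t=\varphi^k(s),\qquad X=N(\,\cdot\,,s_1,\dots,s_{k-1}),
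\]
where the dot indicates an unfilled torus.
Then $\varphi$ extends to a homeomorphism $X(s)\to X(t)$.
We call a pair of distinct slopes $s,t$ obtained in this way a \emph{cyclic pair}.
If it is exotic, then $k\ge2$.

The next lemma is \cite[Proposition~2.2]{Ren}. We include a homological proof.

\begin{lemma}\label{lem:reverse}
For a cyclic pair, $\varphi$ reverses orientation.
\end{lemma}

\begin{proof}
Otherwise $\varphi^k$ acts on $H_1(T_0)$ by an element of $SL_2(\Z)$ of finite order, different from $\pm1$ because $s\ne t$.
So the intersection number $v\cdot\varphi^k v$ is a definite quadratic form on $H_1(T_0;\R)$.
Since $\varphi$ preserves this form, it is definite on all of $H_1(\partial N;\R)$.
But it vanishes on the kernel of $H_1(\partial N;\R)\to H_1(N;\R)$, which is invariant, isotropic and non-zero.
\end{proof}

\subsection{Cone deformation}\label{subsec:cone}

An infinitesimal deformation of a hyperbolic structure is represented by a closed $1$-form with values in the flat bundle $E$ of local Killing fields.
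This bundle is identified with the complexified tangent bundle, the flat connection being $\nabla_uv\pm i\,u\times v$; the sign depends on conventions.
Thus an $E$-valued $1$-form is a complex $2$-tensor.

\begin{theorem}[Hodgson--Kerckhoff]\label{thm:HK}
There is a universal $L_1$ such that the following holds if $L(s)\ge L_1$.
There is a smooth family $M_\alpha$, $0<\alpha\le2\pi$, of hyperbolic cone structures on $X(s)$ with cone angle $\alpha$ along the core $\Sigma$, converging to the complete structure on $X$ as $\alpha\to0$.
The length $\ell_\alpha(\Sigma)$ is at most $C/L(s)^2$, and the tube $U_r$ of radius $r$ about $\Sigma$ is embedded for $r\le4$.
The derivative of the family with respect to $\alpha$ is represented by a closed $E$-valued form $\omega$ which is symmetric and trace-free, and satisfies
\begin{equation}\label{eq:L2}
\int_{M_\alpha-U_1}|\omega|^2\le C\,\frac{\ell_\alpha(\Sigma)}{\alpha}.
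\end{equation}
\end{theorem}

See \cite[Sections~2 and~5]{HK05}, and also \cite[Sections~4--6]{FPS}.
The form $\omega$ is the harmonic representative of \cite{HK98}.
Inequality \eqref{eq:L2} is the bound by the boundary term $b_R(\eta_0,\eta_0)$ in \cite[Section~2]{HK05}, taken at $R=1$.
With the parameter $\alpha^2$ used there, that term is at most $C\alpha^{-4}\operatorname{area}(\partial U_1)\le C\alpha^{-3}\ell_\alpha(\Sigma)$.
Passing to the parameter $\alpha$ multiplies it by $4\alpha^2$.

We also need the thin part of $M_\alpha$.
As in \cite{Kojima98}, replace the metric $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$ on $U_2-\Sigma$ by $dr^2+f(r)^2d\theta^2+g(r)^2dz^2$, where $-\infty<r\le2$.
Here $f$ and $g$ are fixed positive functions with positive first and second derivatives, equal to $\sinh r$ and $\cosh r$ near $r=2$, and to $e^r$ for $r\ll0$.
We obtain a complete metric $g_\alpha$ of finite volume on the interior of $X$, whose curvature is pinched between universal negative constants.
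Let $g_0$ be the complete hyperbolic metric.

Fix a Margulis constant $\varepsilon_0$ for this pinching.
The area of $\partial U_4$ is at most $C/L(s)^2$.
So, after increasing $L_1$, the region bounded by $\partial U_4$ lies in the cusp component of the $\varepsilon_0$-thin part of $g_\alpha$.
The other components are therefore ordinary hyperbolic Margulis tubes in $M_\alpha$, disjoint from each other and from $U_4$.
Likewise, in the hyperbolic manifold $M_{2\pi}$, the tube $U_4$ lies in the Margulis tube of $\Sigma$.

For a primitive non-peripheral class $\gamma$ of unoriented loops in $X$, let $\ell_\alpha(\gamma)$ be the length of its $g_\alpha$-geodesic.
It is continuous in $\alpha\in[0,2\pi]$.
When it is less than $\varepsilon_0$, the geodesic is the core of one of the above tubes, and $\ell_\alpha(\gamma)$ is the real part of the complex length $\cL_\alpha(\gamma)$.

\section{Short geodesics}\label{sec:short}

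The change in length of a single short geodesic during a cone deformation was estimated in \cite{Bromberg} and \cite[Section~7]{FPS}.
In this section, we estimate all of them together.
We associate to $\omega$ a vector field of non-negative divergence, and show that each Margulis tube uses up an amount of this divergence which bounds the relative change of its core.
The idea was suggested by the loss of $L^1$-norm under Poincar\'e series studied by McMullen \cite{McMullen}, although we do not use his results.

\subsection{A vector field of non-negative divergence}

For a $2$-tensor $h$, write $(\curl h)_{ab}=\sum_{j,l}\epsilon_{ajl}\nabla_jh_{lb}$ in an oriented orthonormal frame.
We call a complex, symmetric, trace-free tensor $h$ a \emph{strain field} if
\[
\curl h=ih .
\]
A symmetric trace-free $\omega$ satisfies $u\times\omega v+\omega u\times v=-\omega(u\times v)$.
Hence it is closed as an $E$-valued form exactly when $\curl\omega=\pm i\omega$, with the sign of the flat connection.
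So the form $\omega$ of Theorem~\ref{thm:HK}, or its complex conjugate, is a strain field.

Let $\nabla^2=\operatorname{tr}\nabla\nabla$.
A strain field is divergence-free, because its curl is symmetric.
On symmetric trace-free divergence-free tensors in curvature $-1$, we have the Weitzenb\"ock formula $\curl\curl=-\nabla^2-3$.
Therefore
\begin{equation}\label{eq:elliptic}
\nabla^2h=-2h .
\end{equation}

Let $\cK$ be the three-dimensional space of complex vector fields $n$ on $\HH^3$ satisfying $\nabla_un=i\,u\times n$ for all $u$.
The complex bilinear product $\langle n,n'\rangle$ of two such fields is constant.
We call $n\neq0$ \emph{null} if $\langle n,n\rangle=0$.
In the upper half-space with coordinates $(x_1,x_2,y)$, an example is
\[
n_\infty=(\partial_1-i\partial_2)/\sqrt2,\qquad |n_\infty|=1/y .
\]
Every null field has this form in suitable coordinates.
So null lines correspond to points at infinity, and $w_n=|n|^{-4}$ satisfies $\nabla^2w_n=8w_n$.

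\begin{lemma}\label{lem:eigen}
If $h$ is a strain field and $n$ is null, then the function $H_n=h(n,n)$ satisfies $\nabla^2H_n=8H_n$.
\end{lemma}

\begin{proof}
In an orthonormal frame $(e_j)$,
\[
\nabla^2H_n=(\nabla^2h)(n,n)+4\sum_j(\nabla_jh)(\nabla_jn,n)+2h(\nabla^2n,n)+2\sum_jh(\nabla_jn,\nabla_jn).
\]
The first term is $-2H_n$ by \eqref{eq:elliptic}.
The second is $-4i(\curl h)(n,n)=4H_n$.
The third is $4H_n$, since $\nabla^2n=2n$.
The fourth is $2H_n$, since $\sum_j(e_j\times n)\otimes(e_j\times n)=-n\otimes n$ for null $n$.
\end{proof}

By Kato's inequality, $(\nabla^2-8)|H_n|$ is a non-negative measure.
Where $H_n\ne0$, it has density $|H_n|\,|\nabla\arg H_n|^2$.

Choose a point $o\in\HH^3$, and let $dn$ be the rotation-invariant probability measure on the null fields with $|n(o)|=1$.
Define
\[
V=\int\bigl(w_n\nabla|H_n|-|H_n|\nabla w_n\bigr)\,dn .
\]
The integrand is multiplied by $|a|^{-2}$ when $n$ is multiplied by $a\in\C^*$.
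Also, the visual measure at a point $x$ is $|n(x)|^{-2}$ times that at $o$.
Hence $V$ does not depend on $o$, and it is defined for a strain field on any oriented hyperbolic $3$-manifold, complete or not.
Taking $o$ to be the point under consideration, we get the first of the following formulas. The second holds in the sense of distributions.
\begin{equation}\label{eq:V}
|V|\le C(|h|+|\nabla h|),\qquad
\nu:=\dv V=\int w_n\,(\nabla^2-8)|H_n|\,dn\ \ge0 .
\end{equation}

\begin{lemma}\label{lem:model}
Let $h\ne0$ be a strain field on an open ball $B\subset\HH^3$ with $\nu=0$.
Suppose that $\gamma_*h=h$ on $B\cap\gamma B\ne\emptyset$, where $\gamma$ is a parabolic isometry fixing $\infty$.
Then $V=c_0|h|\,y\partial_y$, where $c_0>0$ is universal.
\end{lemma}

\begin{proof}
By positivity and continuity in $n$, we have $(\nabla^2-8)|H_n|=0$ for all $n$.
By the strong maximum principle, each $H_n$ vanishes either identically or nowhere.
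In the latter case its argument is constant.

Parametrize the null cone quadratically by $\C^2$.
For each $x\in B$, the function $n\mapsto H_n(x)$ is then a binary quartic, which determines $h(x)$.
The ratio of the quartics at two points is a real-valued rational function on $\mathbb{CP}^1$, so it is constant.
Hence $h=fQ$ for a positive function $f$ and a fixed trace-free element $Q\in\operatorname{Sym}^2\cK$.
By invariance, $Q$ is an eigenvector of $\gamma$.
A non-trivial unipotent element has only one eigenline in the space of binary quartics, so $Q$ is a multiple of $n_\infty\otimes n_\infty$.

A direct computation gives
\[
\curl(f\,n\otimes n)=(\nabla f\times n-3if\,n)\otimes n
\]
for null $n$.
Thus $\nabla f\times n_\infty=4if\,n_\infty$, that is, $y\partial_yf=4f$ and $(\partial_2+i\partial_1)f=0$.
As $f$ is real, it is a multiple of $y^4$.
So each $|H_n|$ is a multiple of $y^4$, and
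\[
V=4\int w_n|H_n|\,(y\partial_y-u_n)\,dn ,
\]
where $u_n$ is the unit vector pointing to the point at infinity of $n$.
By symmetry this equals $c_0|h|\,y\partial_y$ for a universal $c_0$.
Since $\langle u_n,y\partial_y\rangle<1$ for almost all $n$, we have $c_0>0$.
\end{proof}

\subsection{Margulis tubes}

Put $\rho=\varepsilon_0/10$.

\begin{lemma}\label{lem:local}
There are universal constants $R_0$ and $C$ with the following property.
Let $\gamma$ be a loxodromic isometry, and let $x$ be a point at distance at least $R_0$ from its axis with $d(x,\gamma x)=\rho$.
Let $u$ be the unit vector field pointing to the axis.
If $h$ is a $\gamma$-invariant strain field on a tube containing the closure of $B(x,4\rho)$, then
\begin{equation}\label{eq:local}
\int_{B(x,\rho)}|h|\le C\,\nu(B(x,4\rho))+\frac2{c_0}\int_{B(x,\rho)}\langle V,u\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Write $B_a=B(x,a\rho)$.
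On $B_4$ we have $|H_n|=P-G$, where $P\ge0$ solves $\nabla^2P=8P$ with boundary values $|H_n|$, and $G\ge0$ is the Green potential of the measure $(\nabla^2-8)|H_n|$.
The integral of $G$ is at most $C$ times the mass of this measure.
Apply Harnack's inequality to $P$, and integrate over $n$ with $o=x$.
On $B_4$, the weights $w_n$ are comparable to $1$, and $\int|H_n|\,dn$ is comparable to $|h|$.
So we obtain
\begin{equation}\label{eq:harnack}
\int_{B_3}|h|\le C\int_{B_1}|h|+C\,\nu(B_4).
\end{equation}

Suppose that the lemma is false.
Then there are $\gamma_j$ and $h_j$ violating \eqref{eq:local} with $R_0=C=j$.
We may assume that $x$ is fixed, that $u_j(x)$ points to $\infty$, and that $\int_{B_3}|h_j|=1$.
By \eqref{eq:elliptic} and elliptic estimates, a subsequence of $h_j$ converges smoothly on compact subsets of $B_3$ to a strain field $h$.
In particular the $V_j$ are uniformly bounded on $B_1$, and so the failure of \eqref{eq:local} gives $\nu_j(B_4)\to0$.
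Hence $h$ has $\nu=0$, and $h\neq0$ by \eqref{eq:harnack}.

The equidistant surfaces about the axes converge to the horospheres centered at $\infty$, and $u_j\to y\partial_y$.
A subsequence of $\gamma_j$ converges to an isometry which preserves these horospheres, and moves every point of the one through $x$ by distance $\rho$.
This isometry is parabolic, so Lemma~\ref{lem:model} applies to $h$.
As $H_n$ is nowhere zero for almost all $n$, dominated convergence gives $V_j\to V=c_0|h|\,y\partial_y$ on $B_1$.
In the limit, the failure of \eqref{eq:local} gives $\int_{B_1}|h|\ge2\int_{B_1}|h|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:tube}
There is a universal $\varepsilon_1\in(0,\rho)$ with the following property.
Let $U$ be an $\varepsilon_0$-Margulis tube whose core has complex length $\cL$, with $\ell=\operatorname{Re}\cL\le\varepsilon_1$.
Let $\omega$ be a closed, symmetric, trace-free $E$-valued form on $U$, inducing the variation $\dot\cL$ of $\cL$.
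Then the corresponding strain field satisfies
\[
|\dot\cL|/\ell\le C\,\nu(U).
\]
\end{lemma}

\begin{proof}
Let $r$ be the distance from the core, and $S_r$ the torus of radius $r$.
Choose $R$ so that the shortest essential loop through a point of $S_R$ has length $\rho$.
Since $9\rho<\varepsilon_0$, the radius of $U$ exceeds $R+4\rho$.
Moreover
\begin{equation}\label{eq:area}
\operatorname{area}S_R=2\pi\ell\sinh R\cosh R\ge c,
\end{equation}
and $R\ge R_0$, once $\varepsilon_1$ is small.
Indeed, $R\to\infty$ as $\ell\to0$, and for large $R$ the flat torus $S_R$ has systole at least $\rho$.

Apply \eqref{eq:local} in the universal cover of $U$, and integrate over $x\in S_R$.
Let $\kappa(r)$ be the area of the part of the lift of $S_R$ within distance $\rho$ of a point at radius $r$.
It vanishes for $|r-R|\ge\rho$, and is at least $c$ for $|r-R|\le\rho/2$.
The analogous area for the distance $4\rho$ is at most $C$.
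By Fubini's theorem,
\[
\int_U\kappa|h|\le C\,\nu(U)+\frac2{c_0}\int_U\kappa\,\langle V,u\rangle .
\]
The function $\psi(r)=\int_r^\infty\kappa$ is non-negative, has compact support in $U$, and has gradient $\kappa u$.
So the last integral equals $-\int_U\psi\,d\nu\le0$, and
\begin{equation}\label{eq:shell}
\int_{|r-R|\le\rho/2}|\omega|\le C\,\nu(U).
\end{equation}

It remains to bound the left side from below.
Let $\xi$ be the flat section of $E$ given by the unit translation along the core, and normalize the complex Killing form by $\langle\xi,\xi\rangle=1$.
The closed scalar form $\langle\omega,\xi\rangle$ has period $0$ on the meridian and $\pm\dot\cL$ on a longitude.
Average $\omega$ over the isometries $\exp(\zeta\xi)$ of $U$, where $\zeta\in\C/(2\pi i\Z+\cL\Z)$.
This preserves these periods and does not increase $\int_{S_r}|\omega|$.

With $\zeta$ as a coordinate on $S_r$, the averaged form restricts to
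\[
\operatorname{Ad}(\exp\zeta\xi)\,(a\,d\zeta+b\,d\bar\zeta),\qquad a,b\in\mathfrak{sl}_2(\C).
\]
It is closed, so $[\xi,b]=0$, and $b=\beta\xi$ for some $\beta\in\C$.
The two periods give $\langle a,\xi\rangle=\beta$ and $2\beta\ell=\pm\dot\cL$.
On $S_r$ we have $|\xi|\ge\cosh r$, while a unit vector in the $\zeta$-plane has length at most $\cosh r$.
So the averaged form has norm at least $c|\beta|$.
Together with \eqref{eq:area} and \eqref{eq:shell}, this proves the lemma.
\end{proof}

\subsection{The total change of lengths}

We return to the family $M_\alpha$ of Theorem~\ref{thm:HK}.

\begin{theorem}\label{thm:sum}
If $L(s)\ge L_1$, then for all $\alpha\in(0,2\pi]$,
\[
\sum_{\gamma\,:\,\ell_\alpha(\gamma)\le\varepsilon_1}\frac1{\ell_\alpha(\gamma)}\left|\frac{d\cL_\alpha(\gamma)}{d\alpha}\right|\le\frac C{L(s)^2}.
\]
\end{theorem}

\begin{proof}
The Margulis tubes of these geodesics are disjoint and lie outside $U_4$.
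By Lemma~\ref{lem:tube}, the sum is at most $C\nu(M_\alpha-U_3)$.
Let $\chi\ge0$ be a fixed function of $r$ which is $0$ on $U_2$ and $1$ outside $U_3$.
By \eqref{eq:V},
\[
\nu(M_\alpha-U_3)\le\int\chi\,d\nu=-\int\langle\nabla\chi,V\rangle\le C\int_{U_3-U_2}(|h|+|\nabla h|).
\]
Integrating \eqref{eq:elliptic} by parts against a radial cutoff gives $\int_{U_3-U_2}|\nabla h|^2\le C\int_{U_4-U_1}|h|^2$.
Also $\vol U_3\le C\alpha\,\ell_\alpha(\Sigma)$.
By the Cauchy--Schwarz inequality and \eqref{eq:L2}, we conclude that $\nu(M_\alpha-U_3)\le C\ell_\alpha(\Sigma)\le C/L(s)^2$.
\end{proof}

For $\varepsilon<\varepsilon_1$, let $\Gamma_\varepsilon(M)$ be the link of all closed geodesics shorter than $\varepsilon$ in a hyperbolic manifold $M$.

\begin{corollary}\label{cor:gap}
Suppose that $L(s)\ge L_1$.
For all $\varepsilon\in(\ell_{2\pi}(\Sigma),\varepsilon_1)$ outside a set of measure at most $C/L(s)^2$ with respect to $d\varepsilon/\varepsilon$, the link $\Gamma_\varepsilon(X(s))$ is isotopic to $\Gamma_\varepsilon(X)\cup\Sigma$.
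\end{corollary}

\begin{proof}
Exclude the numbers $\varepsilon<\varepsilon_1$ which equal $\ell_\alpha(\gamma)$ for some $\gamma$ and some $\alpha$.
There are countably many $\gamma$.
Integrating Theorem~\ref{thm:sum} over $\alpha$ bounds the total variation of the functions $\log\min\{\ell_\alpha(\gamma),\varepsilon_1\}$, and hence the measure of the excluded set.
For any other $\varepsilon$, the finite set of classes with $\ell_\alpha(\gamma)<\varepsilon$ is independent of $\alpha$ by continuity.
Their geodesics are the cores of disjoint tubes, and move by an isotopy in the complement of $\Sigma$.
At $\alpha=0$ they form $\Gamma_\varepsilon(X)$, and at $\alpha=2\pi$ they form $\Gamma_\varepsilon(X(s))-\Sigma$.
\end{proof}

\section{Cosmetic surgeries along long slopes}\label{sec:long}

An isometry $X(s)\to X(t)$ need not take core to core, since $X$ may contain other short geodesics.
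Corollary~\ref{cor:gap} lets us drill out a collection of them which the isometry does respect.

\begin{theorem}\label{thm:structure}
There is a universal constant $L_0\ge 2$ with the following property.
Let $X$ be a one-cusped oriented hyperbolic $3$-manifold, and let $\{s,t\}$ be a cosmetic pair with $\max\{L(s),L(t)\}\ge L_0$.
Then $\{s,t\}$ is a cyclic pair, and every homeomorphism $X(s)\to X(t)$ reverses orientation.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:partner}, both $L(s)$ and $L(t)$ exceed any prescribed universal constant if $L_0$ is large.
So we may assume that both cores are shorter than $\varepsilon_1/2$, and that the two sets excluded in Corollary~\ref{cor:gap} have total measure less than $\log2$.
Choose $\varepsilon\in(\varepsilon_1/2,\varepsilon_1)$ outside both, and put $\Gamma=\Gamma_\varepsilon(X)$.

By Mostow rigidity, a given homeomorphism $X(s)\to X(t)$ is homotopic to an isometry, and this takes $\Gamma_\varepsilon(X(s))$ to $\Gamma_\varepsilon(X(t))$.
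By Corollary~\ref{cor:gap}, we get a self-homeomorphism $\varphi$ of the exterior of $\Gamma$ in $X$.
It takes the collection consisting of $s$ and the meridians of $\Gamma$ to the collection consisting of $t$ and the meridians of $\Gamma$.

Let $T_0=\partial X$, and let $T_i=\varphi^i(T_0)$, $0\le i<k$, be the tori in its orbit.
The meridians on the remaining tori are permuted by $\varphi$.
Fill them in, and extend $\varphi$ to the resulting manifold $N$.
This is the exterior of a geodesic link in $X$, so it is hyperbolic \cite{Kojima88}, and we may isotope $\varphi$ to have finite order.
By induction, $\varphi^i(s)$ is the meridian on $T_i$ for $0<i<k$, and $\varphi^k(s)=t$.
Thus the pair is cyclic.
By Lemma~\ref{lem:reverse}, $\varphi$ reverses orientation, and so does the given homeomorphism.
\end{proof}

\begin{corollary}\label{cor:pure}
For a hyperbolic knot in any closed oriented $3$-manifold, a purely cosmetic pair satisfies $\Delta(s,t)<L_0^2$.
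The number of such pairs is universally bounded.
\end{corollary}

\begin{proof}
All slopes in such pairs have normalized length less than $L_0$.
By \eqref{eq:distance}, any two have distance less than $L_0^2$.
So they have distinct images in the projective line over $\Z/p$, for a fixed prime $p\ge L_0^2$.
\end{proof}

\section{Knots in the $3$-sphere}\label{sec:sphere}

In this section, $K$ is a hyperbolic knot in $S^3$ with exterior $X$, meridian $\mu$ and longitude $\lambda$.
We write $K(p/q)$ for the filling along $p\mu+q\lambda$.
By homology and \cite{GL}, a cosmetic pair has the form $s=p/q$, $t=p/q'$, with $p>0$ and $q,q'\ne0$.
Its distance is $p|q-q'|$.

\subsection{Heegaard Floer homology}

By the rank formula of \cite[Section~9]{OS11}, there are integers $m$ and $r_0\ge|m|$, depending on $K$, such that
\[
\dim\widehat{HF}(K(p/q))=|p-mq|+r_0|q| .
\]
If $r_0=|m|$, then $K$ or its mirror image is an L-space knot, and $|m|=2g(K)-1$.
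In that case $|m|\ge3$, since the trefoil is the only L-space knot of genus one \cite{Ghiggini}.

\begin{lemma}\label{lem:HF}
Let $\{p/q,p/q'\}$ be a cosmetic pair for $K$.
\begin{enumerate}
\item If $qq'>0$, then $K$ or its mirror image is an L-space knot, and $|q|,|q'|\le p/3$.
\item If $p$ divides $q+q'$, then $q'=-q$.
\end{enumerate}
\end{lemma}

\begin{proof}
After taking the mirror image, assume that $m\ge0$.
If $m=0$, then $r_0>0$ and $q'=-q$.
So let $m\ge1$, and write the dimension as
\[
(r_0-m)|q|+\max\{p,\,|2mq-p|\}.
\]
On each side of $q=0$, both terms are non-decreasing in $|q|$.
If $qq'>0$, equality of the dimensions therefore forces $r_0=m$ and $0<q,q'\le p/m$.
This proves (1).

For (2), we may assume by (1) that $q>0>q'$.
If $q<|q'|$, then the dimension is larger at $q'$.
If $q\ge|q'|+p$, then $2mq-p\ge2m|q'|+(2m-1)p$, and equality of the dimensions forces $r_0=m=1$, which is impossible.
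\end{proof}

\subsection{Cyclic pairs in the $3$-sphere}

\begin{lemma}\label{lem:homology}
An exotic cyclic pair for $K$ with $\Delta(s,t)>3$ is $\{n,-n\}$ or $\{1/n,-1/n\}$ for some integer $n$.
\end{lemma}

\begin{proof}
We use the notation of Section~\ref{subsec:cyclic}, so that $k\ge2$.
Orient $s$, regard $s_i=\varphi^is$ as homology classes, and let $A$ be the action of $\varphi^k$ on $H_1(T_0)$.
The manifold $N$ is the exterior of a link in $S^3$ with meridians $\mu,s_1,\dots,s_{k-1}$, and these form a basis of $H_1(N)$.
Hence the kernel $\Lambda$ of $H_1(\partial N)\to H_1(N)$ is a $\varphi$-invariant direct summand of rank $k$.
Moreover, for every prime $\ell$,
\begin{equation}\label{eq:transverse}
(\Lambda/\ell\Lambda)\cap\operatorname{span}(s_1,\dots,s_{k-1})=0\quad\text{in }H_1(\partial N;\Z/\ell).
\end{equation}

\emph{Case 1: $\det A=-1$.}
Then $A^2=1$ and $k$ is odd, so $k\ge3$.
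Since $s$ and $As$ have the same distance from $\lambda$, one of $s\pm As$ is a non-zero multiple of $\lambda$.
Thus $\lambda$ is an eigenvector of $A$.
Up to an overall sign, $A\lambda=-\lambda$ and $A\mu=\mu+j\lambda$ for some $j\in\Z$, and then $q'=jp-q$.
By Lemma~\ref{lem:HF}(2), we have $j=0$ and $q'=-q$.

The two eigenlattices of $\varphi^k$ in $H_1(\partial N)$ are therefore $P_\mu$, spanned by the $\varphi^i\mu$, and $P_\lambda$, spanned by the $\varphi^i\lambda$.
The ranks of the direct summands $\Lambda\cap P_\mu$ and $\Lambda\cap P_\lambda$ add up to $k$.
If a prime $\ell$ divides $p$, then $s_1,\dots,s_{k-1}$ span a hyperplane of $P_\lambda/\ell P_\lambda$.
So $\Lambda\cap P_\lambda$ has rank at most one, by \eqref{eq:transverse}.
Similarly, if a prime divides $q$, then $\Lambda\cap P_\mu$ has rank at most one.
As $k\ge3$, we conclude that $p=1$ or $|q|=1$.

\emph{Case 2: $\det A=1$.}
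We show that this does not occur.
Here $A$ has order $3$, $4$ or $6$, so $\Z[A]$ is the ring of Gaussian or Eisenstein integers.
The module $H_1(T_0)$ is free of rank one over it, and $\Delta(s,t)$ is the norm of $s$.
As $s$ is primitive, its norm is not divisible by the square of the ramified prime, which is $2$ or $3$ respectively.
So $\Delta(s,t)>3$ has an unramified prime factor $\ell$.

Modulo $\ell$, the class $s$ is an eigenvector of $A$, and the two eigenvalues are distinct.
The corresponding eigenspace of $\varphi^k$ in $H_1(\partial N;\Z/\ell)$ is spanned by $s,s_1,\dots,s_{k-1}$.
It meets $\Lambda/\ell\Lambda$ in dimension $k/2$, because $\varphi^k$ makes $\Lambda$ a free $\Z[A]$-module of rank $k/2$.
By \eqref{eq:transverse}, $k=2$.

The characteristic polynomial of $\varphi$ on $H_1(\partial N)$ is now $x^4+x^2+1$, $x^4+1$ or $x^4-x^2+1$, according as $A$ has order $3$, $4$ or $6$.
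It is reducible, since $\Lambda$ is invariant.
So $A$ has order $3$, and $\Lambda$ contains the image of one of the operators $\varphi^2\pm\varphi+1$.
In particular $s+As\pm s_1\in\Lambda$.
Hence the primitive class $s+As=-A^2s$ is null-homologous in $X$, and equals $\pm\lambda$.
Thus the two slopes are $A\lambda$ and $A^{-1}\lambda$.
Writing $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the basis $\mu,\lambda$, they are $b/d$ and $b/(-a)$.
From $ad-bc=1$ and $a+d=-1$ we get
\[
qq'\equiv-1\pmod p,\qquad|q-q'|=1 .
\]

The congruence says that the lens spaces $O(p/q)$ and $O(p/q')$, where $O$ is the unknot, are orientation-reversingly homeomorphic.
So are $K(p/q)$ and $K(p/q')$, by Lemma~\ref{lem:reverse}.
The Casson--Walker invariant changes sign with the orientation, and satisfies \cite{BL}
\[
\lambda_{CW}(K(p/q))=\lambda_{CW}(O(p/q))+\frac q{2p}\Delta_K''(1).
\]
Since $q+q'$ is odd, it follows that $\Delta_K''(1)=0$.

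On the other hand $qq'>0$, so $K$ or its mirror image is an L-space knot by Lemma~\ref{lem:HF}(1).
By \cite{OS05}, its Alexander polynomial is $\pm1+\sum_{j=0}^{l}(-1)^j(x^{n_j}+x^{-n_j})$ with $n_0>\dots>n_l>0$.
Hence $\Delta_K''(1)=2\sum_j(-1)^jn_j^2>0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:restriction}
An exotic cosmetic pair of distance at least $L_0^2$ on a hyperbolic knot in $S^3$ is $\{n,-n\}$ or $\{1/n,-1/n\}$ for some integer $n$.
Only finitely many pairs of distance less than $L_0^2$ are cosmetic for some hyperbolic knot in $S^3$.
\end{theorem}

\begin{proof}
The first statement follows from \eqref{eq:distance}, Theorem~\ref{thm:structure} and Lemma~\ref{lem:homology}.
If $p|q-q'|<L_0^2$, then $p$ is bounded.
So are $q$ and $q'$: this is clear when $qq'<0$, and follows from Lemma~\ref{lem:HF}(1) when $qq'>0$.
\end{proof}

\section{Cosmetic surgeries along $\pm n$ and $\pm1/n$}\label{sec:examples}

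In this section, we realize all the pairs in the first statement of Theorem~\ref{thm:restriction} as exotic cyclic pairs with $k=3$.
As in \cite{Ren}, a Brunnian property will ensure that the knots lie in $S^3$.
We start from a symmetric model, and modify it by tangles which become trivial when any strand is removed.
Fix $n\ge1$, and let $r=p/q$ be $1/n$ or $n$.

\subsection{Two models}

We define a link $J=J_0\cup J_1\cup J_2$ in a closed manifold $Z$, together with an orientation-reversing homeomorphism $\varphi$ of order six such that $\varphi(J_i)=J_{i+1}$.

(a) For $r=1/n$, let $Z=\R^3\cup\{\infty\}$ and $\varphi(x,y,z)=-(y,z,x)$.
Let $J_0$ be the ellipse $x^2+4y^2=4$, $z=0$.
Then $J$ is the Borromean rings. Let $\mu_i,\lambda_i$ be its meridians and longitudes.
The action is free outside the axis $\mathcal A$ of the rotation $\varphi^2$, a circle disjoint from $J$.

(b) For $r=n$, let $P_*$ be the unit sphere in $\C\times\R$ with three small congruent disks removed, centered at the cube roots of unity.
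On $P_*\times S^1$, put
\[
\varphi(z,y,\theta)=(e^{2\pi i/3}z,\,-y,\,\theta+\pi/3).
\]
This generates a free action.
Let $\mu_i$ be the $S^1$-fibers on the boundary tori, and $\lambda_i$ the boundary curves of $P_*$.
Let $Z$ be the filling along the $\mu_i$, let $J$ be the union of the cores, and extend $\varphi$ radially.
We put $\mathcal A=\emptyset$.

In both cases $\varphi^3$ preserves the slopes $\mu_i$ and $\lambda_i$, so it takes the slope $p\mu_i+q\lambda_i$ to $p\mu_i-q\lambda_i$.
The exterior of $J_1\cup J_2$ in $Z$ is a connected sum of two solid tori, whose meridians are the $\lambda_i$ in case (a), and the $\mu_i$ in case (b).
Therefore
\begin{equation}\label{eq:S3}
\text{surgery on $J_1\cup J_2$ along any slopes $p\mu_i\pm q\lambda_i$ yields $S^3$.}
\end{equation}

\subsection{Tangle replacement}

We call a compact orientable $3$-manifold \emph{simple} if it contains no essential sphere, disk, annulus or torus.
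We use the following two results.

\begin{itemize}
\item (Myers \cite[Theorem~1.1]{Myers})
Let $\tau$ be a non-empty proper $1$-manifold in a compact connected $3$-manifold, orientable or not, which meets each boundary sphere at least twice and each boundary projective plane at least once.
Then $\tau$ is homotopic relative to its boundary to a $1$-manifold whose exterior is excellent, and hence hyperbolic with cusps and totally geodesic boundary.
\item (Kawauchi \cite[Theorem~1.1]{Kawauchi})
Let $\tau$ be a non-empty proper $1$-manifold in a compact connected oriented $3$-manifold $M$, which meets each boundary sphere at least three times.
Then there is $\tau^*\subset M$, with the same endpoints and with simple exterior, such that $(M,\tau^*-a^*)$ is homeomorphic to $(M,\tau-a)$ relative to $\partial M$ for each pair of corresponding components $a^*$, $a$.
\end{itemize}

Choose a tripod in $Z-\mathcal A$, with one foot on each $J_i$ and otherwise disjoint from $J$, whose six translates are disjoint.
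Let $B$ be a thin regular neighborhood of it.
Then $(B,B\cap J)$ is a trivial three-string tangle.
Let $W$ be the exterior of $J\cup\bigcup_j\varphi^jB$ in $Z$.

\begin{lemma}
The tripod can be chosen so that $W$ is simple.
\end{lemma}

\begin{proof}
Take the quotient of the exterior of $J\cup\mathcal A$ by the free action, remove a small ball around the center of the tripod, and apply Myers' theorem to the three legs.
After lifting, the exterior $W'$ of $\mathcal A$ in $W$ is hyperbolic with geodesic boundary, hence simple.
This settles case (b).

In case (a), $W\subset S^3$ has connected boundary of genus greater than one, so it is neither Seifert fibered nor an $I$-bundle over a closed surface.
Suppose that it is not simple.
The equivariant versions of the sphere theorem, the loop theorem and the characteristic submanifold \cite{Dunwoody,MY,MS} give an essential sphere, disk, annulus or torus $S$ with $\varphi^2S=S$ or $\varphi^2S\cap S=\emptyset$.
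If $S$ meets $\mathcal A$, then it is invariant under a rotation of order three.
So it is a sphere meeting $\mathcal A$ twice, a disk meeting it once, or a torus meeting it three times.
The last is impossible in $S^3$ by parity.
In every case, therefore, $S\cap W'$ is a sphere, disk, annulus or torus.
It is inessential in $W'$, and then $S$ is inessential in $W$, a contradiction.
\end{proof}

Let $d\ge2$.
Divide $B$ by concentric spheres $F_0=\partial B,F_1,\dots,F_d$ into $d$ shells, each meeting $J$ in six radial arcs, and a ball containing a trivial three-string tangle.
On each sphere draw three disjoint curves, the $i$-th surrounding the two points of $J_i$.
We take them parallel from one sphere to the next, and such that all of them bound disjoint disks in $B-J$.
We call these curves and their translates under $\varphi$ the \emph{markers}.

Replace the tangle in the inner ball, and those in the shells, by tangles given by Kawauchi's theorem, using the same tangle in every shell.
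Make the corresponding replacements in the translates of $B$.
We obtain a $\varphi$-invariant link $J^*=J_0^*\cup J_1^*\cup J_2^*$.
There is a homeomorphism
\begin{equation}\label{eq:brunnian}
(Z,\,J_1^*\cup J_2^*)\cong(Z,\,J_1\cup J_2)
\end{equation}
which is the identity on all the spheres and outside the six balls.
We may assume that it commutes with $\varphi^3$, by choosing it on $B$, $\varphi B$ and $\varphi^2B$ first.

Let $N^*$ be the exterior of the union of $J^*$ and the markers, and let $T_i$ be the torus around $J_i^*$.
By \eqref{eq:brunnian} and symmetry, the two slopes on $T_i$ preserved by $\varphi^3$ again form a basis $\mu_i,\lambda_i$, with $\mu_i$ the meridian.
Put $s_0=p\mu_0+q\lambda_0$ and $s_i=\varphi^i(s_0)$.

For each marker $e$ in $B$, choose an integer $m_e$.
Perform $1/m_e$-surgery on $e$, with respect to the framing given by its sphere, and the corresponding surgeries on its translates.
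This fills $N^*$ to a manifold $N$ with three boundary tori, on which $\varphi$ acts.
Once $J_0^*$ is erased, the markers bound disjoint disks missing $J_1^*\cup J_2^*$, so these surgeries have no effect.
By \eqref{eq:S3} and \eqref{eq:brunnian},
\[
X=N(\,\cdot\,,s_1,s_2)
\]
is the exterior of a knot $K$ in $S^3$ with meridian $\mu_0$.

The slopes $p\mu_0\pm q\lambda_0$ form a cyclic pair whenever $N$ is hyperbolic, and in any case $\varphi$ identifies the two fillings.
If $\lambda_0+j\mu_0$ is the longitude of $K$, then comparing first homology gives $|p-jq|=|p+jq|$, so $j=0$.
Hence
\begin{equation}\label{eq:cosmetic}
K(r)\cong-K(-r).
\end{equation}

\subsection{Hyperbolicity and chirality}

The markers cut each punctured sphere $\varphi^jF_l$ into four pairs of pants, which we call \emph{walls}.
The walls cut $N^*$ into \emph{pieces}, namely $W$ and the exteriors of the tangles.
Each piece is simple, and its boundary consists of walls and annuli in $\partial N^*$.
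By Thurston's hyperbolization theorem, it has a hyperbolic structure of finite volume in which the annuli are rank one cusps and the walls are totally geodesic.
Thrice-punctured spheres are rigid, so these structures glue to the complete hyperbolic structure of $N^*$.

The pieces, and the isometries gluing them, belong to a finite list independent of $d$.
This has two consequences.
First, the systole of $N^*$ is bounded below independently of $d$.
Indeed, every closed geodesic meets a fixed compact part of some piece, on which the injectivity radius is bounded below.
Second, each cusp torus $T_i$ contains at least $d$ copies of a fixed flat annulus with core $\mu_i$.
So every slope on $T_i$ other than $\mu_i$ has normalized length at least a fixed multiple of $\sqrt d$.

\begin{lemma}\label{lem:pants}
Every properly embedded, totally geodesic thrice-punctured sphere $Q$ in $N^*$ lies in a single piece.
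\end{lemma}

\begin{proof}
Otherwise $Q$ crosses the walls along disjoint simple geodesics.
These are arcs joining cusps, and they cut $Q$ into ideal polygons with at most one puncture.
After truncating the cusps, such a polygon is a disk or an annulus properly embedded in a piece.
One of its boundary curves alternates between essential arcs in walls and spanning arcs of the cusp annuli.
This curve has positive geometric intersection number with the cores of the cusp annuli.
The other boundary curve, if there is one, is parallel to such a core.
So the disk or annulus is essential, contradicting the simplicity of the piece.
\end{proof}

\begin{lemma}\label{lem:isometry}
Let $\iota$ be an isometry of $N^*$ which preserves $T_0$ and each $\varphi$-orbit of marker cusps.
Then $\iota(T_1)=T_1$.
\end{lemma}

\begin{proof}
Let $e_0,e_1,e_2$ be the markers on $F_1$, and let $D,D'$ be the two shell pieces adjacent to $F_1$.
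Let $P$ be the wall bounded by $e_0,e_1,e_2$, and let $P_i$ be the wall bounded by $e_i$ and two meridians of $J_i^*$.
By Lemma~\ref{lem:pants}, $\iota(P)$ lies in a piece, which must be $\varphi^jD$ or $\varphi^jD'$ for some $j$.
So $\iota'=\varphi^{-j}\iota$ preserves each cusp $e_i$, and $\iota'(P_i)$ lies in $D$ or $D'$.

The mod $2$ first homology of a shell piece is generated by the meridians of its six strands, the only relation being that their sum is zero.
The class of $e_i$ is the sum of the two meridians belonging to $J_i^*$.
Hence the other two cusps of $\iota'(P_i)$ lie on $T_i$, and $\iota'(T_i)=T_i$ for all $i$.
Since $\iota(T_0)=T_0$, the integer $j$ is divisible by three, and the lemma follows.
\end{proof}

We can now complete the answer to the first question of the introduction.

\begin{theorem}\label{thm:main}
Let $n\ge1$, and let $r$ be $n$ or $1/n$.
There are infinitely many chiral hyperbolic knots $K$ in $S^3$ such that $K(r)$ is hyperbolic and is orientation-reversingly homeomorphic to $K(-r)$.
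For these knots the pair $\{r,-r\}$ is exotic.
Conversely, only finitely many other pairs of slopes occur as exotic cosmetic pairs on hyperbolic knots in $S^3$.
\end{theorem}

\begin{proof}
The converse is Theorem~\ref{thm:restriction}.
For the existence, we use the following consequence of \cite[Theorem~7.28]{FPS}.
Suppose that at most three cusps of a hyperbolic manifold are filled along slopes whose normalized lengths are large in terms of a lower bound for its systole.
Then the result is hyperbolic, and the cores are geodesics, each shorter than all other primitive closed geodesics.

So we can fix $d$ so large that $X^*=N^*(\,\cdot\,,s_1,s_2)$ and $N^*(s_0,s_1,s_2)$ are hyperbolic, the marker cusps being left unfilled, and that the two cores are the shortest geodesics of $X^*$.
We may also assume that $\mu_1$ is the unique shortest slope on $T_1$.

Next take the integers $m_e$ large, and such that the ratio of any two of them is very large or very small.
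By Thurston's Dehn surgery theorem, $X$ and $K(r)$ are hyperbolic, and the cores of the marker fillings are the shortest geodesics of $X$.
The cores in the orbit of $e$ have lengths comparable to $m_e^{-2}$, with constants depending only on $X^*$ \cite{NZ}.
So every isometry of $X$ preserves each of these orbits.

Suppose that $X$ has an orientation-reversing isometry.
It induces one of $X^*$, and then an orientation-reversing isometry $\iota$ of $N^*$ which preserves $T_0$, the set $\{s_1,s_2\}$, and each orbit of marker cusps.
By Lemma~\ref{lem:isometry}, $\iota$ preserves $T_1$, and hence both slopes $s_1$ and $\mu_1$.
Two distinct slopes preserved by an orientation-reversing isometry of a flat torus are perpendicular.
So $s_1\perp\mu_1$.
The same argument for $\varphi^3$ gives $\lambda_1\perp\mu_1$.
Then $s_1=\lambda_1$, which is false.

Thus $K$ is chiral.
Every self-homeomorphism of $X$ then preserves the orientation, the longitude and the meridian \cite{GL}, so it fixes all slopes.
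By \eqref{eq:cosmetic}, $\{r,-r\}$ is an exotic chirally cosmetic pair.
Finally, the systole of $X$ tends to zero as the $m_e$ tend to infinity, so we obtain infinitely many knots.
\end{proof}

In view of Theorem~\ref{thm:main}, we end with the following.

\begin{question}
Is every exotic cosmetic pair on a hyperbolic knot in $S^3$ of the form $\{n,-n\}$ or $\{1/n,-1/n\}$?
For example, is there a chiral hyperbolic knot with $K(3/2)\cong-K(-3/2)$?
\end{question}

\end{document}
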